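\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SL}{\mathrm{SL}}
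\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}

\begin{document}
\title[The Kudla--Millson lift for complex orthogonal groups]
{The Kudla--Millson Lift and a Hodge Type Theorem for Complex Orthogonal Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kudla--Millson theta lift for a quadratic space of dimension $m$
over a number field with complex places. The classes of the special cycles are
the Fourier coefficients of a modular form of weight $m/2$, and we prove that
the resulting lift of cusp forms is injective in cohomology. For compact
quotients we determine its image, using Arthur's classification. For $m\geq9$
and a cocompact congruence lattice in $\SO(m,\C)$ defined by a quadratic form,
it follows that the cohomology of degree $m-1$ is spanned by totally geodesic
cycles and invariant forms. We also obtain exact formulas for the first two
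Betti numbers that can differ from those of the compact dual.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theta series of Kudla and Millson \cite{KM86,KM90} connect totally geodesic
cycles on orthogonal locally symmetric spaces with holomorphic modular forms.
Pairing such a series with a cusp form produces a cohomology class. The
applications of this lift depend on two questions: whether it is injective, and
what its image is.

Over $\Q$, injectivity was studied in \cite{Bru02,BF10,Zuf24}, among other
works. Li, Zhang and Zuffetti \cite{LZZ} recently proved it over totally real
fields, for lattices of signature $(n,2)$ that split off two hyperbolic planes,
and deduced lower bounds for Betti numbers. The image was determined in low
degree by Bergeron, Millson and Moeglin \cite{BMM}. This gave cases of the Hodge
conjecture and led to the proof of the Noether--Lefschetz conjecture \cite{BLMM}.

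In these works the geometry comes from the real groups $\OO(p,q)$. Here we
consider both questions when the base field has \emph{complex places}, so that
the geometry comes from $\OO(m,\C)$. The modular forms are then no longer
holomorphic. Over an imaginary quadratic field they are Bianchi modular forms.

\subsection{Fourier expansions and special cycles}
Throughout, $F$ is a number field with $s\geq1$ complex places. We write $\A$,
$\A_f$, $\Oc$, $\df$ for its adeles, finite adeles, integers and different. Let
$(V,q)$ be a quadratic space over $F$ of dimension $m\geq3$, \emph{positive
definite at every real place}. Put
\[
G=\SL_2,\qquad H=\OO(V),\qquad \D=\big(\SO(m,\C)/\SO(m)\big)^s,\qquad N=s(m-1).
\]
A compact open subgroup $K\subset H(\A_f)$ defines $\Gamma_K=\SO(V)(F)\cap K$
and $Y_K=\Gamma_K\backslash\D$. The orbifold $Y_K$ is compact if $F$ has a real
place.

A vector $x\in V$ with $q(x)\neq0$ determines a totally geodesic subspace
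$\D_x\subset\D$ of codimension $N$. For $t\in F^\times$ and a
$\Gamma_K$-invariant Schwartz function $\varphi$ on $V(\A_f)$, the sum of the
$\varphi(x)\D_x$ over $q(x)=t$ descends to a \emph{special cycle} $Z(t,\varphi)$
on $Y_K$. Our starting point is the following result, see
Theorem~\ref{thm:fourier}.

\begin{theorem}\label{intro:mod}
There is a modular form of weight $m/2$ over $F$, with values in $H^N(Y_K,\C)$,
whose $t$-th Fourier coefficient is $[Z(t,\varphi)]\,W_t$ for every
$t\in F^\times$.
\end{theorem}

Here $W_t$ is the Whittaker function \eqref{eq:W}. Its factor at a complex place
is a multiple of $y^{m/2}K_{m/2-1}(4\pi|t|y)$.

\subsection{The theta lifts}
Let $L\subset V$ be an even $\Oc$-lattice. We assume that
\begin{equation}\label{eq:hyp}
\text{$L\otimes\Oc_v$ splits off two hyperbolic planes at every finite place $v$.}
\end{equation}
This condition is local, so it allows $V$ to be anisotropic. It holds for all
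maximal lattices if $m\geq7$. Let $\Gamma_L$ be the subgroup of $\SO(L)$ acting
trivially on $L^\vee/L$, and let $Y_L=\Gamma_L\backslash\D$. We denote by $S_L$
the space of vector-valued cusp forms of weight $m/2$ attached to $L$. The theta
series behind Theorem~\ref{intro:mod} defines an antilinear lift $\Lambda_L$
from $S_L$ to the $N$-forms on $Y_L$.

\begin{theorem}\label{intro:inj}
Let $m\geq7$ and assume \eqref{eq:hyp}. The forms $\Lambda_L(f)$ are
square-integrable and harmonic, and the induced map $S_L\to H^N(Y_L,\C)$ is
injective.
\end{theorem}

This includes the non-compact quotients that arise when $F$ is totally complex.

\subsection{Surjectivity of the lift and applications}
Suppose now that $F$ has exactly one complex place and at least one real place,
for example $F=\Q(\sqrt[3]{2})$. Then $\Gamma_K$ is a cocompact lattice in
$\SO(m,\C)$. For odd $m\geq5$, Margulis' arithmeticity theorem shows that every
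cocompact lattice is of this form up to commensurability.

The invariant forms on $\D$ span a subspace of $H^*(Y_K,\C)$ isomorphic to the
cohomology of the compact group $\SO(m)$. For $m\geq9$, this subspace is the
whole cohomology in degrees less than $m-2$ \cite{Enr79}. Our main result
concerns the next two degrees.

\begin{theorem}\label{intro:main}
Let $F$ have exactly one complex place and at least one real place, and let
$m\geq9$.
\begin{enumerate}[label=(\roman*)]
\item For every $K$, the space $H^{m-1}(Y_K,\C)$ is spanned by the classes of
special cycles and of invariant forms.
\item If $L$ satisfies \eqref{eq:hyp}, then
\[
H^{m-1}(Y_L,\C)=\Lambda_L(S_L)\oplus H^{m-1}(\SO(m),\C),
\]
and the Betti numbers satisfy
\[
b_j(\Gamma_L)=b_j(\SO(m))+\dim S_L\qquad\text{for $j=m-2$ and $j=m-1$.}
\]
\end{enumerate}
\end{theorem}

See Theorem~\ref{thm:surj} for a version with any number of complex places.

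\begin{corollary}\label{intro:cor}
Let $F$ and $m$ be as in Theorem~\ref{intro:main}. There is a $K$ with
$b_{m-2}(\Gamma_K)>b_{m-2}(\SO(m))$ if and only if there is a non-zero cusp form
of weight $m/2$ over $F$.
\end{corollary}

Theorems~\ref{intro:mod} and~\ref{intro:inj} are unconditional.
Theorem~\ref{intro:main}, Theorem~\ref{thm:surj} and the ``only if'' part of
Corollary~\ref{intro:cor} use Arthur's classification \cite{Art13} for split
symplectic and odd orthogonal groups. Like the results of \cite{BMM}, they
inherit its hypotheses, which \cite{AGIKMS} reduces to the twisted weighted
fundamental lemma. We do not determine the image of the lift when $F$ is totally
complex.

\subsection{Comparison with earlier work}
The proof of Theorem~\ref{intro:mod} follows the plan of \cite{KM86,KM90}, with
the Schwartz form of Definition~\ref{def:phi} at the complex places. Forms of a
similar kind for Hermitian groups were studied by Shi \cite{Shi}. Non-vanishing
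results for geometric cycles of complex groups, by another method, are due to
Paul \cite{Pau}.

For Theorem~\ref{intro:inj} we use the Rallis inner product formula, as J.-S.~Li
\cite{Li92} did over totally real fields, together with the mixed model that is
central to \cite{LZZ}. The estimate at the cusps is a weak analogue of the
boundary computations of Funke and Millson \cite{FM13}.

The strategy for Theorem~\ref{intro:main} is that of \cite{BMM}. Arthur's theory
produces a pole of an $L$-function, the pole produces a theta lift
\cite{Moe97,GJS}, and a generation property of the Fock model, as in \cite{HH12},
reduces to the special Schwartz form. The first step has to be done anew at a
complex place. We move to a split group by theta lifts in the stable range, an
idea of Gan and Ichino \cite{GI18} also used in \cite{CZ}. We then read off the
Arthur parameter from a single $K$-type, using the description of complex Arthur
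packets by Moeglin and Renard \cite{MR17}.

\section{Preliminaries}

\subsection{Locally symmetric spaces}\label{sec:spaces}
We write $q(x)=(x,x)/2$. At each archimedean place $v$ we fix an orthonormal
basis $e_1,\dots,e_m$ of $V_v$, and we put $K_\infty=\prod_{v\mid\infty}\SO(m)$.
Then $\D=H(F_\infty)^0/K_\infty$. A point of $\D$ is a choice, at each complex
place, of a real form of $V_v$ on which $q$ is positive definite. The tangent
space at the base point is $\pf=\bigoplus\pf_v$, where $\pf_v$ consists of the
matrices $iA$ with $A$ real and skew-symmetric. We define $u_{ab}\in\pf_v^*$ by
$u_{ab}(iA)=A_{ab}$. Exterior powers and enveloping algebras are complexified.

Let $H^+\subset H(\A)$ be the image of $\mathrm{Spin}(V)(\A)$, that is, the common
kernel of the determinant and the spinor norm. By strong approximation,
\[
H_K=H(F)H(F_\infty)^0K
\]
equals $H(F)H^+K$. It is therefore an open normal subgroup of finite index in
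$H(\A)$, and $Y_K=H(F)\backslash H_K/K_\infty K$. We view $N$-forms on $Y_K$ as
$K_\infty$-equivariant functions $H(F)\backslash H_K/K\to\bigwedge^N\pf^*$. The
inner product $(\alpha,\beta)$ of two forms is taken with total mass $1$, so it
does not change when $K$ shrinks. A \emph{twisting character} is a continuous
character of $H(\A)$ that is trivial on $H(F)H^+$.

\subsection{Weil representation}\label{sec:weil}
Let $\psi$ be the standard character of $F\backslash\A$, with
$\psi_v(b)=\exp(2\pi i\operatorname{Tr}_{F_v/\R}b)$ for $v\mid\infty$. Let $G'_\A$ be
the metaplectic cover of $G(\A)$, and let $\omega$ be the Weil representation of
$G'_\A\times H(\A)$ on $\Sc(V(\A))$. We write
$n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$,
$m(a)=\left(\begin{smallmatrix}a&0\\0&a^{-1}\end{smallmatrix}\right)$, and
\[
\theta(g,h,\phi)=\sum_{x\in V}\omega(g)\phi(h^{-1}x),\qquad\phi\in\Sc(V(\A)).
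\]

Suppose that $V$, or a completion of it, is the sum of a space $V_0$ and $j$
hyperbolic planes. A Fourier transform along one isotropic line in each plane
gives the \emph{mixed model}, see \cite[Section~2.4]{LZZ}. It consists of
functions of $x_0\in V_0$ and of a $j\times2$ matrix $\eta$, and
\begin{equation}\label{eq:mixed}
\omega(g)\phi(x_0,\eta)=\omega_0(g)\phi(x_0,\eta g),
\end{equation}
where $\omega_0$ is the Weil representation of $V_0$.

Let $v$ be archimedean, and let $\gf_v$ and $\hf_v$ be the real Lie algebras of
$G(F_v)$ and $H(F_v)$. The Gaussian $\phi^0_v$ is $e^{-2\pi q(x)}$ if $v$ is real,
and $e^{-2\pi\|x\|^2}$ with $\|x\|^2=\sum|x_a|^2$ if $v$ is complex. Its products
with polynomials on the real vector space $V_v$ form a dense subspace
$\Fc_v\subset\Sc(V_v)$. For complex $v$, let $\Pc_v\subset\Fc_v$ consist of the
functions $Q\phi_v^0$ with $Q$ \emph{holomorphic} and homogeneous of degree $m-2$.
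We write $\tau_k$ for the representation of $\SO(m)$, or of $\OO(m)$, on harmonic
polynomials of degree $k$. The next lemma is proved in
Appendix~\ref{app:fock}.

\begin{lemma}\label{lem:fock}
Let $v$ be complex.
\begin{enumerate}[label=(\roman*)]
\item The elements of $\Pc_v$ are highest weight vectors of weight $m-2$ for
$\SU(2)\subset G(F_v)$.
\item Every highest weight vector of weight $m-2$ in $\Fc_v$ lies in
$U(\hf_v)\Pc_v$.
\item If $m\geq5$, the $\tau_{m-2}$-isotypic part of $\Fc_v$ under $\SO(m)$ lies in
$U(\gf_v)\Pc_v$.
\end{enumerate}
If $v$ is real, the $\SO(m)$-invariant part of $\Fc_v$ is $U(\gf_v)\phi_v^0$.
\end{lemma}

At a complex place, $\gf_v\otimes\C$ and $\hf_v\otimes\C$ each have a holomorphic
and an antiholomorphic factor. Let $C_G^\pm$ and $C_H^\pm$ be their Casimir
elements. Each pair of factors acts by the same differential operators as at a
real place, in the variables $x_a$ or $\bar x_a$. So the identity of Shintani and
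Howe, see \cite[Theorem~4.1]{LZZ}, gives
\begin{equation}\label{eq:casimir}
\omega(C_H^\pm)=\kappa\,\omega(C_G^\pm-\lambda)
\end{equation}
for real constants $\kappa\neq0$ and $\lambda$. Evaluating at $x=0$ shows that
$\lambda$ is the eigenvalue of $C_G^\pm$ on $g\mapsto\omega(g)\phi_v^0(0)$. This is
the function $y^{m/2}$ on hyperbolic $3$-space.

\subsection{Lattices and modular forms}
\begin{definition}\label{def:mf}
A \emph{modular form of weight $m/2$} is an automorphic form $f$ on
$G(F)\backslash G'_\A$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The non-trivial element of the kernel of $G'_\A\to G(\A)$ acts by $(-1)^m$.
\item At each real place, $f$ is holomorphic of weight $m/2$.
\item At each complex place, $f$ is a highest weight vector of weight $m-2$ for
$\SU(2)$, and $C_G^\pm f=\lambda f$.
\end{enumerate}
We denote by $S$ the space of cusp forms among them.
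\end{definition}

For $m=2k$, these are the usual Hilbert--Bianchi cusp forms of parallel weight
$k$, of all levels.

An $\Oc$-lattice $L\subset V$ is \emph{even} if $q(L)\subset\df^{-1}$. Its dual is
$L^\vee=\{x:(x,L)\subset\df^{-1}\}$. The hyperbolic plane in \eqref{eq:hyp} is
$\Oc_v\oplus\df_v^{-1}$ with the form $xy$. Let $K_L$ be the subgroup of
$\OO(\widehat L)$ acting trivially on $L^\vee/L$, so that $\Gamma_L=\Gamma_{K_L}$.

For $\mu\in L^\vee/L$, let $\varphi_\mu$ be the characteristic function of
$\mu+\widehat L$. The span $\Sc_L$ of these functions is stable under the preimage
$\widehat\Gamma'$ of $\SL_2(\widehat\Oc)$. We put
\[
S_L=\operatorname{Hom}_{\widehat\Gamma'}(\Sc_L,S),
\]
and write $f_\mu=f(\varphi_\mu)$ for $f\in S_L$. The $\varphi_\mu$ are orthogonal
and have equal norms, so the tensor
\begin{equation}\label{eq:inv}
\textstyle\sum_\mu\varphi_\mu\otimes\overline{f_\mu}
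\quad\text{is $\widehat\Gamma'$-invariant.}
\end{equation}

\subsection{The theta function}
Fix a complex place $v$. For $x\in V_v=\C^m$, consider the $1$-forms and
$(m-1)$-forms
\[
\xi_a(x)=\sum_bu_{ab}x_b,\qquad
\Omega_a=(-1)^{a-1}\xi_1\wedge\dots\wedge\widehat{\xi_a}\wedge\dots\wedge\xi_m .
\]
Skew-symmetry gives $\sum x_a\xi_a=0$. Multiplying this relation by the $\xi_c$
with $c\neq a,b$ yields $x_b\Omega_a=x_a\Omega_b$. Hence
\begin{equation}\label{eq:P}
P_v(x)=\Omega_a(x)/x_a
\end{equation}
does not depend on $a$, and it is a holomorphic polynomial of degree $m-2$.
Taking $b\neq a$ in $P_v=\Omega_b/x_b$, we see that
\begin{equation}\label{eq:wedge}
\xi_a\wedge P_v=0\qquad\text{for all $a$.}
\end{equation}

Identify $u_{ab}$ with $e_a\wedge e_b\in\bigwedge^2\C^m$, so that
$\xi_a=e_a\wedge x$. Then $h\cdot P_v(x)=\det(h)P_v(hx)$ for $h\in\GL_m(\C)$. Since
$\operatorname{Sym}^{m-2}\C^m$ is irreducible under $\GL_m(\C)$, the values of $P_v$
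span a subspace
\[
E_v\cong\operatorname{Sym}^{m-2}\C^m\otimes\det
\]
of $\bigwedge^{m-1}\pf_v^*$, and the coefficients of $P_v\phi_v^0$ span $\Pc_v$. We
order the complex places and put $E=\bigotimes E_v\subset\bigwedge^N\pf^*$.

\begin{definition}\label{def:phi}
Let $\varphi_v=P_v\phi_v^0$ for $v$ complex and $\varphi_v=\phi_v^0$ for $v$ real. We
put
\[
\varphi_\infty=\textstyle\bigotimes_{v\mid\infty}\varphi_v
\in[\Sc(V(F_\infty))\otimes E]^{K_\infty}.
\]
For $\varphi\in\Sc(V(\A_f))$ and $g\in G'_\A$, we denote by $\Theta(g,\varphi)$ the
$N$-form on $\D$ given by $h\mapsto\theta(g,h,\varphi_\infty\varphi)$.
\end{definition}

\begin{lemma}\label{lem:closed}
For every $x$, the form $h\mapsto\varphi_\infty(h^{-1}x)$ on $\D$ is closed. Hence
so is $\Theta(g,\varphi)$.
\end{lemma}

\begin{proof}
We work at one complex place. Differentiating $x\mapsto e^{-itA}x$ shows that the
differential is
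\[
d=-i\sum_a\xi_a(x)\wedge\frac{\partial}{\partial x_a}
+i\sum_a\xi_a(\bar x)\wedge\frac{\partial}{\partial\bar x_a}.
\]
Since $\sum x_a\xi_a(\bar x)=-\sum\bar x_a\xi_a(x)$, we get
\[
d\varphi_v=\Big(-i\sum_a\xi_a\wedge\frac{\partial P_v}{\partial x_a}
+4\pi i\sum_a\bar x_a\,\xi_a\wedge P_v\Big)\phi_v^0 .
\]
The second sum vanishes by \eqref{eq:wedge}. The form $\xi_a$ does not involve
$x_a$, so each term of the first sum is $\partial(\xi_a\wedge P_v)/\partial x_a=0$.
Finally, $\omega(g)$ commutes with $d$.
\end{proof}

\section{The Fourier expansion of the theta function}

Let $t\in F^\times$ be positive at all real places, and choose a square root
$\sqrt{t_v}$ at each complex place. For $x\in V$ with $q(x)=t$, let $\D_x\subset\D$
be the set of tuples of real forms that contain $x/\sqrt{t_v}$ for every complex
$v$. It is a copy of $(\SO(m-1,\C)/\SO(m-1))^s$, and has codimension $N$.

If $x/\sqrt{t_v}$ is a positive multiple of $e_1$, the conormal space at the base
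point is spanned by $u_{21},\dots,u_{m1}$, and
$P_v(e_1)=u_{21}\wedge\dots\wedge u_{m1}$. So we may co-orient $\D_x$ by the form
$\bigotimes P_v(x/\sqrt{t_v})$. This choice is compatible with the action of
$H(F_\infty)^0$.

\begin{definition}
For a $\Gamma_K$-invariant $\varphi\in\Sc(V(\A_f))$, the \emph{special cycle} is the
locally finite sum
\[
Z(t,\varphi)=\sum_{x\in V,\ q(x)=t}\varphi(x)\,\D_x .
\]
It has a class in $H^N(Y_K,\C)$. If $t$ is negative at a real place, the sum is
empty.
\end{definition}

The exponential map identifies $\D$ with the normal bundle of $\D_x$. For $g$ in
the archimedean part $G'_\infty$ of $G'_\A$, let $W_t(g)$ be the integral of
$\omega(g)\varphi_\infty(x)$ over a fibre. By equivariance it depends neither on the
fibre nor on $x$.

\begin{lemma}
For $g=n(b)m(\sqrt y)$ with $y_v>0$, we have
\begin{equation}\label{eq:W}
\begin{split}
W_t(g)=\psi_\infty(tb)&\prod_{v\text{ real}}y_v^{m/4}e^{-2\pi t_vy_v}\\
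&\times\prod_{v\text{ complex}}
\Big(\frac{\sqrt{t_v}}{2|\sqrt{t_v}|}\Big)^{m-2}y_v^{m/2}K_{m/2-1}(4\pi|t_v|y_v).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The real factors are clear. At a complex place we have to integrate
$y^{m/2}\varphi_v(\rho e_1)$, where $\rho=\sqrt{2y}\sqrt{t_v}$. The fibre is the orbit
of the group $\SO_0(1,m-1)$ that preserves $\R e_1\oplus i\R^{m-1}$. It is a
hyperbolic space with orthonormal coframe $u_{21},\dots,u_{m1}$, and the $u_{ab}$
with $a,b\geq2$ vanish on it.

At distance $r$ from the origin, the vector $h^{-1}e_1$ has first coordinate
$\cosh r$ and satisfies $\|h^{-1}e_1\|^2=\cosh2r$. By \eqref{eq:P} with $a=1$, the
integral of $\varphi_v(\rho e_1)$ is
\[
\rho^{m-2}\,\frac{2\pi^{(m-1)/2}}{\Gamma((m-1)/2)}
\int_0^\infty(\cosh r\,\sinh r)^{m-2}e^{-2\pi|\rho|^2\cosh2r}\,dr .
\]
Now use
$K_\nu(z)=\frac{\sqrt\pi\,(z/2)^\nu}{\Gamma(\nu+1/2)}
\int_0^\infty e^{-z\cosh u}\sinh^{2\nu}u\,du$ with $u=2r$ and $\nu=m/2-1$. The
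result is $(\rho/2|\rho|)^{m-2}K_{m/2-1}(2\pi|\rho|^2)$.
\end{proof}

The product $[Z(t,\varphi)]\,W_t$ does not depend on the square roots.

\begin{theorem}\label{thm:fourier}
Let $\varphi$ be $\Gamma_K$-invariant. Then $g\mapsto[\Theta(g,\varphi)]$ is a modular
form of weight $m/2$ with values in $H^N(Y_K,\C)$. For $t\neq0$ and
$g\in G'_\infty$, its $t$-th Fourier coefficient is $[Z(t,\varphi)]\,W_t(g)$. If $V$ is
anisotropic, its constant term at any $g\in G'_\A$ is the class of an invariant
form.
\end{theorem}

\begin{proof}
The periods of $\Theta(g,\varphi)$ over compact cycles are smooth functions of
moderate growth on $G(F)\backslash G'_\A$. Conditions (i) and (ii) of
Definition~\ref{def:mf} are clear, and the first half of (iii) is
Lemma~\ref{lem:fock}(i). The centre of $U(\hf_v)$ acts on relative Lie algebra
cohomology as it acts on the trivial representation \cite[I.4.1]{BW}. Hence
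$\omega(C_H^\pm)\varphi_\infty$ is the differential of an element of
$[\Sc(V(F_\infty))\otimes\bigwedge^{N-1}\pf^*]^{K_\infty}$, and its theta series is
exact. By \eqref{eq:casimir}, this gives the second half of (iii).

The $t$-th Fourier coefficient of $\Theta$ is $\sum_{q(x)=t}\varphi(x)\Phi_x$, where
$\Phi_x=\omega(g)\varphi_\infty(x)$. The form $\Phi_x$ is closed, and it decays faster
than any exponential of the distance to $\D_x$, as do its derivatives. Let
$\delta_u$ be multiplication by $u$ in the normal bundle of $\D_x$, and let $\iota$
be contraction with the Euler vector field. Then
\[
\delta_R^*\Phi_x-\Phi_x=d\int_1^R\delta_u^*(\iota\Phi_x)\,\frac{du}{u}.
\]
A component of degree $j$ along the fibres has a pullback under $\delta_u$ of local
$L^1$-norm $O(u^{j-N})$. So, as $R\to\infty$, the form $\delta_R^*\Phi_x$ tends to
$W_t(g)$ times the current of integration over $\D_x$. For the same reason the
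integral tends to a locally integrable form $\beta_x$.

The construction of $\beta_x$ is equivariant in $x$. On a compact subset of $\D$,
the $L^1$-norm of $\beta_x$ is rapidly decreasing in $\|x\|$. Therefore
$\sum\varphi(x)\beta_x$ converges to a $\Gamma_K$-invariant current. Its differential
is the difference between $W_t(g)Z(t,\varphi)$ and the Fourier coefficient.

If $V$ is anisotropic, the constant term is $\omega(g)(\varphi_\infty\varphi)(0)$,
which is an invariant form.
\end{proof}

\section{Harmonicity and injectivity of the lifts}

From now on $m\geq7$. For a cusp form $f$ and $\phi\in\Sc(V(\A))$, put
\[
\theta(f,\phi)(h)=\int_{G(F)\backslash G(\A)}\theta(g,h,\phi)\overline{f(g)}\,dg .
\]

\begin{definition}
For $f\in S$ and $\varphi\in\Sc(V(\A_f))$, let
$\Lambda(f,\varphi)=\theta(f,\varphi_\infty\varphi)$. The \emph{Kudla--Millson lift} of
$f\in S_L$ is the $N$-form $\Lambda_L(f)=\sum_\mu\Lambda(f_\mu,\varphi_\mu)$ on $Y_L$.
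\end{definition}

\subsection{The inner product formula}
Since $m>6$, Weil's form of the Siegel--Weil formula \cite{Wei65} applies in
genus $r=1,2$. It says that the theta series of $\Phi\in\Sc(V(\A)^r)$ is absolutely
integrable over $H(F)\backslash H(\A)$, and that its mean is an absolutely
convergent Siegel Eisenstein series. For $r=2$, unfolding against cusp forms
gives the Rallis inner product formula, see \cite{Ral84} and
\cite[Section~2]{Li92}. With $R$ denoting right translation, it reads
\begin{equation}\label{eq:rallis}
\int\theta(f_1,\phi_1)\overline{\theta(f_2,\phi_2)}\,dh
=\int_{G(\A)}\langle\omega(g)\phi_1,\phi_2\rangle\,
\overline{\langle R(g)f_1,f_2\rangle}\,dg .
\end{equation}

\begin{lemma}\label{lem:comp}
In the Siegel--Weil formula for $r\leq2$, and in \eqref{eq:rallis}, the mean may be
taken over $H(F)\backslash H_K$, for any $K$.
\end{lemma}

\begin{proof}
We show that the theta series of $\Phi$ is orthogonal to every non-trivial
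character $\chi$ of $H(\A)/H_K$. After unfolding, the contribution of the orbit of
$x\in V^r$ contains the integral of $\chi$ over $H_x(F)\backslash H_x(\A)$. The
stabilizer $H_x$ contains the orthogonal group of a non-degenerate subspace of
dimension at least $m-4\geq3$. At every place, this group takes all the values of
the determinant and spinor norm that $H$ takes. So $\chi$ is non-trivial on
$H_x(\A)$, and the integral vanishes.
\end{proof}

\subsection{Harmonicity}
When $Y_K$ is not compact we need the following lemma, which is proved in
Appendix~\ref{app:growth}.

\begin{lemma}\label{lem:growth}
Let $F$ be totally complex, and let $\alpha$ be a finite sum of forms
$\Lambda(f,\varphi)$ on $Y_K$. Then $\alpha$ is square-integrable. If $\alpha$ is exact
and coclosed, then $\alpha=0$.
\end{lemma}

\begin{proposition}\label{prop:harm}
Let $\alpha$ be a finite sum of forms $\Lambda(f,\varphi)$ on $Y_K$. Then $\alpha$ is
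square-integrable, harmonic, and orthogonal to the invariant forms. If
$\alpha\neq0$, then its class in $H^N(Y_K,\C)$ is non-zero.
\end{proposition}

\begin{proof}
The operator $C_G^++C_G^-$ is symmetric. By \eqref{eq:casimir} and
Definition~\ref{def:mf}, the Casimir element of $H(F_\infty)$ therefore annihilates
$\alpha$. By Kuga's lemma \cite[II.2.5]{BW}, so does the Laplacian. A
square-integrable form with this property on a complete manifold is closed and
coclosed. The last assertion now follows from Hodge theory if $F$ has a real
place, and from Lemma~\ref{lem:growth} otherwise. By Lemma~\ref{lem:comp}, the
mean of a coefficient of $\Lambda(f,\varphi)$ is the inner product of an Eisenstein
series with $f$, which is zero.
\end{proof}

\subsection{Injectivity}
Together with Proposition~\ref{prop:harm}, the next result proves
Theorem~\ref{intro:inj}.

\begin{theorem}\label{thm:inj}
If $L$ satisfies \eqref{eq:hyp}, then $\Lambda_L$ is injective. Moreover, for every
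non-zero $f\in S$ there is a $\varphi$ such that $\Lambda(f,\varphi)$ is a non-zero
form on $\D$.
\end{theorem}

\begin{proof}
Suppose that $f\in S_L$ has a non-zero component $f_\nu$ and that $\Lambda_L(f)=0$.
Consider functions $\phi_\infty=\bigotimes\phi_v$ with $\phi_v=\phi_v^0$ at the real
places. We claim that
\begin{equation}\label{eq:vanish}
\textstyle\sum_\mu\theta(f_\mu,\phi_\infty\varphi_\mu)=0\quad\text{on $H_{K_L}$}
\end{equation}
for every choice of $\phi_v$ at the complex places. By assumption this holds for
$\phi_v\in\Pc_v$. Differentiating in $h$ and using Lemma~\ref{lem:fock}(ii), it
holds for all highest weight vectors of weight $m-2$ in $\Fc_v$. The other weight
spaces of the $\SU(2)$-isotypic parts of $\Fc_v$ pair trivially with $f_\mu$. The
claim follows by density.

By \eqref{eq:vanish}, \eqref{eq:rallis} and Lemma~\ref{lem:comp}, we have
\begin{equation}\label{eq:zero}
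\int_{G(\A)}\sum_\mu\langle\omega(g)(\phi_\infty\varphi_\mu),\phi'\rangle\,
\overline{\langle R(g)f_\mu,f_\nu\rangle}\,dg=0
\end{equation}
for every $\phi'=\bigotimes\phi'_v$. We contradict this by a suitable choice. Let
$\Sigma$ be a finite set of finite places, containing those that divide $2\df$ or
the order of $L^\vee/L$.

\emph{Real places.} Take $\phi'_v=\phi_v^0$. Both $\phi_v^0$ and $f_\mu$ are lowest
weight vectors of the discrete series of weight $m/2$. By Schur orthogonality,
the integration over $G(F_v)$ contributes a positive constant.

\emph{Places in $\Sigma$.} Use the mixed model for two hyperbolic planes in
$L\otimes\Oc_v$. Up to a common constant, $\varphi_{\mu,v}$ becomes
$\varphi^0_{\mu}\otimes1_{M_2(\Oc_v)}$, where $\varphi_\mu^0$ is the characteristic
function of a coset in the orthogonal complement. Take
$\phi'_v=\varphi^0_\nu\otimes1_{\GL_2(\Oc_v)}$. For $\eta\in\GL_2(\Oc_v)$, the matrix
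$\eta g$ is integral only if $g\in\SL_2(\Oc_v)$. By \eqref{eq:mixed}, the coefficient
$\langle\omega(g)\varphi_{\mu,v},\phi'_v\rangle$ is thus supported on $\SL_2(\Oc_v)$.
There it is a fixed positive multiple of
$\langle\omega(g)\varphi_{\mu,v},\varphi_{\nu,v}\rangle$. By \eqref{eq:inv}, the
integration over these places contributes a positive constant and leaves only the
term $\mu=\nu$.

\emph{Complex places.} Use again the mixed model for two hyperbolic planes. Take
$\phi_v=\phi'_v=\phi_0\otimes u$, where $\phi_0$ is a unit vector and $u\geq0$ is
supported near the identity matrix. The coefficient is
\[
\langle\omega_0(g)\phi_0,\phi_0\rangle\int u(\eta g)u(\eta)\,d\eta .
\]
After rescaling $u$, it is an approximate identity on $G(F_v)$ as the support of
$u$ shrinks.

\emph{The remaining places.} Take $\phi'_v=1_{L\otimes\Oc_v}$, and give
$\SL_2(\Oc_v)$ volume $1$. The integrand is invariant under this group. Let $q_v$
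be the order of the residue field and $\varpi$ a uniformizer. For $j\geq1$, the
double coset of $m(\varpi^j)$ has volume at most $2q_v^{2j}$, and the coefficient has
modulus $q_v^{-jm/2}$ on it. So the $L^1$-norm of the coefficient outside
$\SL_2(\Oc_v)$ is $O(q_v^{2-m/2})$. This is summable over $v$ because $m\geq7$.

The left side of \eqref{eq:zero} is therefore a positive multiple of
$\|f_\nu\|^2+\varepsilon$, where $\varepsilon\to0$ as $\Sigma$ grows and the supports
of the functions $u$ shrink. This is a contradiction.

For the second assertion we argue in the same way with the single form $f$, and
let $\Sigma$ contain the places where $f$ is ramified. Each $V_v$ with $v\in\Sigma$
has Witt index at least $2$, so we can treat these places like the complex ones.
\end{proof}

\section{Surjectivity of the lifts}

In this section $F$ has a real place, so $Y_K$ is compact. We keep the assumption
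$m\geq7$. Let $\Hc(Y_K)$ be the space of harmonic $N$-forms that take values in $E$
and are orthogonal to the invariant forms.

\begin{theorem}\label{thm:surj}
\begin{enumerate}[label=(\roman*)]
\item The class of every form in $\Hc(Y_K)$ is a linear combination of classes of
special cycles and of invariant forms.
\item If $L$ satisfies \eqref{eq:hyp}, then $\Lambda_L\colon S_L\to\Hc(Y_L)$ is
bijective.
\end{enumerate}
\end{theorem}

\subsection{Cohomological representations}
We recall the classification of \cite{Enr79,VZ84}. The irreducible unitary
representations of $\SO(m,\C)$ with non-zero cohomology are indexed by the standard
parabolic subgroups $Q=MU$, and $Q=\SO(m,\C)$ gives the trivial one. The
representation $A_Q$ has trivial infinitesimal character. It contains once the
$\SO(m)$-type whose highest weight is the sum $2\rho_U$ of the roots in $U$. Its
other types are obtained by adding roots in $U$. Its cohomology is that of the
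compact form of $M$, shifted by $\dim_\C U$.

Let $J$ be the representation attached to the stabilizer of an isotropic line. Its
lowest type is $\tau_{m-2}$, and
\begin{equation}\label{eq:cohJ}
H^j(\hf_v,\SO(m);J)\cong H^{j-(m-2)}\big(\mathrm U(1)\times\SO(m-2),\C\big).
\end{equation}
This space is one-dimensional for $j=m-2$ and for $j=m-1$.

\begin{lemma}\label{lem:J}
Let $A_Q$ be non-trivial.
\begin{enumerate}[label=(\roman*)]
\item If $[A_Q\otimes E_v]^{\SO(m)}\neq0$, then $A_Q=J$. Moreover
$[J\otimes E_v]^{\SO(m)}$ is a line.
\item If $m\geq9$ and $A_Q$ has cohomology in a degree at most $m-1$, then $A_Q=J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ stabilize an isotropic flag whose largest member has dimension $e$, where
$1\leq e\leq m/2$. After conjugating by $\OO(m)$ if necessary, the first $e$
coordinates of $2\rho_U$ have sum $e(m-e-1)$, and those of any root in $U$ have
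non-negative sum. The constituents of $E_v$ are $\tau_{m-2},\tau_{m-4},\dots$, each
with multiplicity one. If $\tau_k$ occurs in $A_Q$ with $k\leq m-2$, then
$e(m-e-1)\leq k$. This forces $e=1$ and $k=m-2$, which proves (i).

For (ii), note that $\dim_\C U\geq e(2m-3e-1)/2$. This is a concave function of $e$.
For $m\geq9$ it exceeds $m-1$ at both $e=2$ and $e=\lfloor m/2\rfloor$.
\end{proof}

We say that an irreducible automorphic representation $\pi$ of $H(\A)$ is \emph{of
type $J$} if its restriction to the identity component of $H(F_v)$ is $J$ at every
complex place and trivial at every real place. Note that $J$ is stable under
conjugation by $\OO(m,\C)$, and so has two extensions to this group.

By strong approximation, a representation that is trivial on $\SO(m,\C)$ at one
complex place is trivial on $H^+$. So Lemma~\ref{lem:J}(i) shows that a form in
$\Hc(Y_K)$, extended by zero from $H_K$ to $H(\A)$, has its coefficients in a sum of
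representations of type $J$.

\subsection{Poles of $L$-functions}
We write $[a]$ for the representation of $\SL_2(\C)$ of dimension $a$, and also for
the multiset $\{\frac{a-1}2,\frac{a-3}2,\dots,\frac{1-a}2\}$. We use the following
results.

\begin{enumerate}[label=(\Alph*)]
\item\label{A} (Li \cite{Li89,Li97}, see also \cite[Section~2]{GI18}.) Consider a
symplectic--orthogonal dual pair over $F$ whose second member is split and of
sufficiently large rank. If $\pi$ occurs in the discrete spectrum of the first
member, then its local theta lifts are non-zero, and their tensor product occurs
in the discrete spectrum of the second member. Metaplectic covers are understood
if the quadratic space has odd dimension.

\item\label{B} (Howe \cite[Sections~3 and~4]{How89}.) At a complex place, the Fock
model of such a pair is the symmetric algebra of the tensor product of the two
standard representations of the maximal compact subgroups. Let
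$\pi_1\otimes\pi_2$ be an irreducible quotient. If a $K$-type of $\pi_1$ occurs in
degree $k$, then the quotient map is non-zero in some degree at most $k$.

\item\label{C} (Arthur \cite[Theorem~1.5.2]{Art13}.) A discrete automorphic
representation $\Pi$ of $\Sp_{2n}$ or of the split group $\SO_{2n+1}$ has a parameter
$\Psi=\boxplus_i\,\sigma_i\boxtimes[a_i]$, where the $\sigma_i$ are self-dual unitary
cuspidal representations of general linear groups. Each $\Pi_v$ lies in the packet
of $\Psi_v$. In particular $\Psi$ gives the infinitesimal character of $\Pi$ and
almost all of its Satake parameters.

\item\label{D} (Moeglin--Renard \cite[Sections~6 and~11]{MR17}.) Let $v$ be complex.
Suppose that $\Psi_v$ is the sum of blocks $(z/\bar z)^{\pm\alpha_i}\boxtimes[a_i]$ with
$\alpha_i>0$, and of a parameter that is trivial on $\C^\times$. Then every member of
the packet is induced from a Levi subgroup $\prod_i\GL_{a_i}(\C)\times G_0$, with the
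character $(\det/|\det|)^{2\alpha_i}$ on the $i$-th factor.

\item\label{E} (Moeglin \cite{Moe97}, Ginzburg--Jiang--Soudry
\cite[Theorem~1.1(1)]{GJS}.) Let $\pi$ be a cuspidal representation of $H(\A)$ and
let $\chi$ be a quadratic Hecke character. Suppose that the partial standard
$L$-function of $\pi$, twisted by $\chi$, has a pole at $m/2-j>0$. Then the twist of
$\pi$ by some twisting character has a non-zero theta lift to $\Mp_{2j}(\A)$.
\end{enumerate}

\begin{proposition}\label{prop:lift}
If $\pi$ is of type $J$, then some twist of $\pi$ has a non-zero theta lift to
$G'_\A$.
\end{proposition}

\begin{proof}
Fix a complex place $v$. After twisting by the determinant at $v$ and at a real
place, if necessary, $\pi_v$ contains the $\OO(m)$-type $\tau_{m-2}$.

\emph{Step 1: passing to a split group.} If $m$ is even, let $\Pi$ be the lift of
$\pi$ to $\Sp_{2n}$ given by \ref{A}. If $m$ is odd, lift $\pi$ to $\Mp_{2n}$, and let
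$\Pi$ be the further lift to the split group $\SO_{2n'+1}$. Put $b_1=2n+1-m$ and, for
odd $m$, put $b_2=2n'-2n$. We choose $b_2>b_1>2m$. For even $m$, all terms involving
$b_2$ below are to be omitted.

Each lift adds one block $[b_i]$ to the Satake parameters, up to twists by
quadratic Hecke characters \cite{Ral82,Kud86}. It adds the same block to the
infinitesimal character \cite{Prz96}. Thus both the holomorphic and the
antiholomorphic infinitesimal character of $\Pi_v$ are given by the multiset
\[
I=I_0\cup[b_1]\cup[b_2],\qquad
I_0=\begin{cases}[m-1]\cup[1]&\text{if $m$ is even,}\\ [m-1]&\text{if $m$ is odd.}\end{cases}
\]
By \ref{B}, applied once or twice, $\Pi_v$ has a $K$-type contained in the $k$-th
tensor power of the standard representation for some $k\leq m-2$. Every weight
$(w_j)$ of this $K$-type satisfies
\begin{equation}\label{eq:l1}
\textstyle\sum_j|w_j|\leq m-2 .
\end{equation}

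\emph{Step 2: the parameter at $v$.} Let $\Psi$ be the parameter of $\Pi$, and write
\[
\Psi_v=\textstyle\bigoplus_iz^{\alpha_i}\bar z^{\beta_i}\boxtimes[a_i].
\]
Local components of unitary cuspidal representations of general linear groups are
unitary and generic, so $|\operatorname{Re}(\alpha_i+\beta_i)|<1$. Both
$\alpha_i+[a_i]$ and $\beta_i+[a_i]$ lie in $I\subset\frac m2+\Z$. Hence
$\alpha_i+\beta_i$ is an integer, and so $\beta_i=-\alpha_i\in\frac12\Z$. By \ref{D},
Frobenius reciprocity and \eqref{eq:l1}, we obtain
\begin{equation}\label{eq:bound}
\sum_{\alpha_i>0}\alpha_ia_i\leq\frac m2-1 .
\end{equation}
For $\alpha_i>0$, the largest element of $\alpha_i+[a_i]$ is
\begin{equation}\label{eq:top}
\alpha_i+\frac{a_i-1}2\leq\alpha_ia_i\leq\frac m2-1 .
\end{equation}
By self-duality, the bound $m/2-1$ also holds for blocks with $\alpha_i<0$. So all
larger elements of $I$ come from blocks with $\alpha_i=0$. Looking at the largest
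elements in turn, we find that $\Psi_v$ contains $1\boxtimes[b_2]$ and
$1\boxtimes[b_1]$. The other blocks make up $I_0$.

Consider the block among these that contains $m/2-1$. It cannot have
$\alpha_i<0$, since its dual would then contain a larger element. If it has
$\alpha_i=0$, it is $[m-1]$. Otherwise equality holds throughout \eqref{eq:top}, so
either $a_i=1$, or $\alpha_i=\frac12$ and $a_i=m-2$. In the second case the block and
its dual would have $2(m-2)>m$ elements, which is impossible. Hence $a_i=1$ and
$\alpha_i=m/2-1$. By \eqref{eq:bound}, all blocks apart from this one and its dual
have $\alpha_i=0$. They are therefore $[m-3]$ and, for even $m$, also $[1]$.

\emph{Step 3: the global parameter.} The block sizes of $\Psi_v$ are thus $b_2$,
$b_1$, $a$ and some ones, where $a=m-1$ or $a=m-3$. Each of the first three sizes
occurs only once. So
\[
\Psi=\chi_2\boxtimes[b_2]\ \boxplus\ \chi_1\boxtimes[b_1]\ \boxplus\
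\chi_0\boxtimes[a]\ \boxplus\ \sigma,
\]
where the $\chi_i$ are quadratic characters and $\sigma$ is a possibly empty sum of
unitary cuspidal representations.

We compare this with the Satake parameters in Step~1. At a finite place $w$, those
of $\sigma$ have modulus less than $q_w^{1/2}$ \cite{JS81}. The eigenvalues of largest
modulus then show that the two blocks of size $b_2$ agree, and after removing
them, that the two blocks of size $b_1$ agree. Hence almost all Satake parameters
of $\pi$ are those of a quadratic twist of $\chi_0\boxtimes[a]\boxplus\sigma$.

If $a=m-1$, almost all components of $\pi$ are characters. By strong approximation
$\pi$ is then a character, which is absurd. So $a=m-3$. For a suitable quadratic
character $\chi$ and a quadratic twist $\sigma'$ of $\sigma$, the partial $L$-functions
satisfy
\[
L^\Sigma(z,\pi\otimes\chi)=L^\Sigma(z,\sigma')\prod_{j\in[m-3]}\zeta_F^\Sigma(z+j).
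\]
At $z=m/2-1$ the first factor is an absolutely convergent Euler product
\cite{JS81}, and the zeta functions are evaluated at $1,2,\dots,m-3$. So there is a
pole, and \ref{E} applies with $j=1$.
\end{proof}

\subsection{Special cycles and harmonic forms}
For $\alpha\in\Hc(Y_K)$ and any $\varphi\in\Sc(V(\A_f))$, put
\[
\Theta_\alpha(g,\varphi)=\big(\Theta(g,\varphi),\alpha\big),
\]
computed at a level that fixes $\varphi$. By Theorem~\ref{thm:fourier} this is a
modular form of weight $m/2$. Its constant term vanishes because $\alpha$ is
orthogonal to the invariant forms, so it lies in $S$.

\begin{proposition}\label{prop:detect}
If $\Theta_\alpha(\cdot,\varphi)=0$ for all $\varphi$, then $\alpha=0$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the space of $K_\infty$-equivariant functions
$\beta\colon H(F)\backslash H(\A)\to E$ whose coefficients lie in a finite sum of
representations of type $J$. Let $\mathcal W_0\subset\mathcal W$ consist of those
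$\beta$ for which $\chi\beta$ is orthogonal to $\theta(g,\cdot,\varphi_\infty\varphi)$, for
all $g$, all $\varphi$ and all twisting characters $\chi$.

The extension of $\alpha$ by zero lies in $\mathcal W_0$. Indeed, choose an open
normal subgroup $K'\subset K$ that fixes $\varphi$ and lies in the kernel of $\chi$.
Then $H_K$ is a union of cosets $H_{K'}k$ with $k\in K$. On each of them $\chi$ is
constant, and the integral is a multiple of $\Theta_\alpha(g,\omega(k)\varphi)=0$.

It remains to show that $\mathcal W_0=0$. This space is stable under twisting, under
$H(\A_f)$, and under $\prod_{v\mid\infty}\OO(m)$, which preserves $\varphi_\infty$ up to
sign. Suppose that it is non-zero. Since $[J\otimes E_v]^{\SO(m)}$ is a line,
$\mathcal W_0$ contains $[\pi\otimes E]^{K_\infty}$ for some irreducible automorphic
subspace $\pi$ of type $J$. By Proposition~\ref{prop:lift}, applied to $\bar\pi$, we may
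twist $\pi$ so that the theta functions are not all orthogonal to it.

Let $p(\phi)$ be the projection of $\theta(1,\cdot,\phi)$ to $\pi$. By density, $p$ is a
non-zero equivariant map on $\bigotimes_{v\mid\infty}\Fc_v\otimes\Sc(V(\A_f))$, and so
it is onto the $K_\infty$-finite vectors of $\pi$. It is therefore non-zero on the
part of type $\tau_{m-2}$ at the complex places and of trivial type at the real
places. By Lemma~\ref{lem:fock}, this part is generated under the $U(\gf_v)$ by the
coefficients of the functions $\varphi_\infty\varphi$. Hence
$\theta(g,\cdot,\varphi_\infty\varphi)$ has a non-zero projection to
$[\pi\otimes E]^{K_\infty}$ for some $g$ and $\varphi$. This contradicts the definition
of $\mathcal W_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surj}]
Harmonic projection acts on the coefficients of a form as the projection to the
kernel of the Casimir operator. So it preserves the forms with values in $E$. By
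Theorem~\ref{thm:fourier}, the harmonic representative of $Z(t,\varphi)$ is thus the
sum of an invariant form and an element of $\Hc(Y_K)$.

For $\alpha\in\Hc(Y_K)$ and any $\varphi$, let $\ell_t(\varphi)$ be the inner product of
this representative with $\alpha$, computed at a level that fixes $\varphi$. The
functional $\ell_t$ is $\Gamma_K$-invariant. If all the $\ell_t$ vanish, then
$\Theta_\alpha(\cdot,\varphi)$ vanishes on $G'_\infty$ for every $\varphi$. It then
vanishes on $G'_\A$, since the finite part of $g$ can be absorbed into $\varphi$. In
that case $\alpha=0$ by Proposition~\ref{prop:detect}.

(i) Suppose that $\alpha$ is orthogonal to all special cycles on $Y_K$. Averaging
$\varphi$ over its finite $\Gamma_K$-orbit shows that all the $\ell_t$ vanish. So
$\alpha=0$, which proves (i).

(ii) By Proposition~\ref{prop:harm} and Theorem~\ref{thm:inj}, the lift is an
injection into $\Hc(Y_L)$. Let $\alpha\in\Hc(Y_L)$ be orthogonal to its image. The map
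$\varphi\mapsto\Theta_\alpha(\cdot,\varphi)$ on $\Sc_L$ is an element $f\in S_L$, and
\[
\textstyle\sum_\mu\|f_\mu\|^2=(\Lambda_L(f),\alpha)=0 .
\]
Translating by $m(a)$, we find that $\ell_t$ vanishes on the functions
\begin{equation}\label{eq:scaled}
x\mapsto\varphi_\mu(ax),\qquad a\in\A_f^\times,\quad\mu\in L^\vee/L .
\end{equation}

We deduce that $\ell_t=0$. By strong approximation, $\ell_t$ is invariant under
$K^+=K_L\cap H^+$, so it suffices to consider $K^+$-invariant $\varphi$. Moreover
$\ell_t(\varphi)$ depends only on the restriction of $\varphi$ to the quadric
$\{x\in V(\A_f):q(x)=t\}$. For each $x$ on this quadric there is an idele $a$ such
that $ax$ is primitive in $\widehat L^\vee$. Up to $\widehat\Oc^\times$, only finitely
many $a$ occur on the support of $\varphi$.

By \eqref{eq:hyp} and Eichler's criterion, two primitive vectors of
$L^\vee\otimes\Oc_v$ with the same norm and the same class modulo $L\otimes\Oc_v$
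differ by a product of Eichler transformations. See \cite[\S10]{Eic52}, or
\cite[Proposition~3.3]{GHS09}, whose proof applies over $\Oc_v$. These
transformations lie in $K^+$. So on the quadric, $\varphi$ is a finite linear
combination of characteristic functions of sets
\[
\{x:\ ax\text{ is primitive in }\widehat L^\vee\text{ and }ax\in\mu+\widehat L\}.
\]
M\"obius inversion removes the primitivity condition, and the resulting sum is
finite because $t\neq0$. It expresses $\varphi$ on the quadric in terms of the
functions \eqref{eq:scaled}. Hence $\ell_t=0$ for all $t$, and $\alpha=0$.
\end{proof}

\subsection{Betti numbers}
\begin{proof}[Proof of Theorem~\ref{intro:main} and Corollary~\ref{intro:cor}]
Let $\mu_K$ be the multiplicity of $J$ in $L^2(\Gamma_K\backslash\SO(m,\C))$. By
Matsushima's formula \cite[VII.3.2]{BW}, Lemma~\ref{lem:J}(ii) and \eqref{eq:cohJ},
\[
b_j(\Gamma_K)=b_j(\SO(m))+\mu_K\qquad\text{for $j=m-2$ and $j=m-1$.}
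\]
By Lemma~\ref{lem:J}(i) we have $\dim\Hc(Y_K)=\mu_K$. So $H^{m-1}(Y_K,\C)$ is the
direct sum of $\Hc(Y_K)$ and the invariant forms, and Theorem~\ref{intro:main}
follows from Theorem~\ref{thm:surj}.

If $S\neq0$, then $\Hc(Y_K)\neq0$ for some $K$, by Theorem~\ref{thm:inj} and
Proposition~\ref{prop:harm}. If $S=0$, then $\Hc(Y_K)=0$ for every $K$, by
Proposition~\ref{prop:detect}. This proves the corollary.
\end{proof}

\appendix
\section{The Fock model and growth at the cusps}

\subsection{Proof of Lemma~\ref{lem:fock}}\label{app:fock}
Let $v$ be complex. The commuting operators
\[
z_a=x_a-\frac1{2\pi}\frac{\partial}{\partial\bar x_a},\qquad
w_a=\bar x_a-\frac1{2\pi}\frac{\partial}{\partial x_a},
\]
applied to $\phi_v^0$, identify $\Fc_v$ with $\C[z,w]$. The group $\SU(2)$ acts on each
pair $(z_a,w_a)$ by its standard representation, with $z_a$ of weight $1$. Since
$Q(z)\phi_v^0=Q(2x)\phi_v^0$, the space $\Pc_v$ consists of the polynomials of degree
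$m-2$ in $z$ alone. This gives (i).

By classical invariant theory, the algebra of highest weight vectors for $\SU(2)$
is generated by the $z_a$ and the minors $z_aw_b-z_bw_a$. So a highest weight vector
of weight $m-2$ is a sum of products of minors with elements of $\Pc_v$. The element
$i(E_{ab}-E_{ba})$ of $\pf_v$ acts as multiplication by $-i\pi(z_aw_b-z_bw_a)$ plus an
operator that lowers the degree. Now (ii) follows by induction on the degree.

Every polynomial is a sum of products of $\OO(m)$-harmonic polynomials with
monomials in the invariants $\sum z_a^2$, $\sum z_aw_a$ and $\sum w_a^2$. By
\cite{KV78}, the harmonic polynomials of type $\tau_{m-2}$ form one copy of
$\tau_{m-2}\otimes\operatorname{Sym}^{m-2}\C^2$. This copy lies in the $\SU(2)$-span of
$\Pc_v$. Multiplication by each of the three invariants is the leading term of an
element of $\gf_v\otimes\C$. So (iii) also follows by induction on the degree. The
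same argument, with the single invariant $\sum z_a^2$, treats a real place. \qed

\subsection{Proof of Lemma~\ref{lem:growth}}\label{app:growth}
Here $d=[F:\Q]=2s$. Choose a Witt decomposition
$V=U_1\oplus\dots\oplus U_r\oplus V_r$, with $V_r$ anisotropic and with hyperbolic
planes $U_i=F\varepsilon_i+F\varepsilon_i'$. Put $V_j=(U_1+\dots+U_j)^\perp$. We may take
the orthonormal bases of Section~\ref{sec:spaces} to be adapted to this
decomposition, and we may assume that $\Gamma_K$ is torsion-free.

Let $B$ be the stabilizer of the flag defined by $\varepsilon_1,\dots,\varepsilon_r$. Let
$a\in\R_{>0}^r$ act at all archimedean places by $\varepsilon_i\mapsto a_i\varepsilon_i$ and
$\varepsilon'_i\mapsto a_i^{-1}\varepsilon'_i$. By reduction theory it suffices to consider
points $h=bah_f$, where $b\in B(\A)$ and $h_f\in H(\A_f)$ lie in compact sets and
\[
a_1\gg a_2\gg\dots\gg a_r\gg1 .
\]
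Here $\gg$ means greater up to a fixed constant. The elements $a^{-1}ba$ then stay in
a compact subset of $B(\A)$.

The Iwasawa decomposition splits $\pf$ into weight spaces for $a$. Choose a
corresponding orthonormal basis $u_T$ of $\bigwedge^N\pf^*$, and let $n(T)\in\Z^r$ be
the sum of the roots that occur in $u_T$. In the special frames of \cite{Bor74}, the
form $u_T$ has size $a^{-n(T)}$ and $*u_T$ has size $a^{n(T)-2\rho}$, where
$2\rho=(d(m-2i))_i$. Let $\varphi_T$ be the coefficient of $u_T$ in $\varphi_\infty$, and put
$\mathbf d=(d,\dots,d)$. We claim that
\begin{equation}\label{eq:est}
|\theta(g,h,\varphi_T\varphi)|\ll\min\big(a^{n(T)},\,a^{2\mathbf d-n(T)}\big),
\end{equation}
with a constant of moderate growth in $g$.

In the mixed model for $U_1,\dots,U_r$, the theta function is a sum over $x_0\in V_r$
and rows $\eta_1,\dots,\eta_r\in F^2$. The element $a$ multiplies $\eta_i$ by $a_i$ and
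contributes the factor $a^{\mathbf d}$. This gives the bound $a^{\mathbf d}$, and proves
\eqref{eq:est} if $n(T)=\mathbf d$.

Otherwise let $j$ be the first index with $n_j(T)\neq d$. For $x\in V_j\otimes F_v$,
formula \eqref{eq:P} writes $P_v(x)$, up to sign, as the product of the analogous
form for $V_j$ with the $\xi_c(x)$ attached to the basis vectors of $U_1,\dots,U_j$.
Among the first $j$ coordinates of the weight, each of the two factors attached to
$U_i$ contributes $1$ to the $i$-th coordinate, and there are no other
contributions. Summing over the $s$ places, we see that $\varphi_T$ vanishes on
$V_j(F_\infty)$.

Setting $\eta_1=\dots=\eta_j=0$ amounts to integrating over the span of
$\varepsilon_1,\dots,\varepsilon_j$ and restricting to $V_j$. This operation is equivariant
for $G'_\A\times B(\A)$. As $\varphi_T$ is a holomorphic polynomial times the Gaussian,
the mean value property shows that the result is a multiple of
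$\varphi_T|_{V_j(F_\infty)}=0$. So only terms with $\eta_i\neq0$ for some $i\leq j$ remain.
Their sum is $O(a^{\mathbf d}a_j^{-M})$ for every $M$. Since $a^{\pm(n(T)-\mathbf d)}$ is a
monomial in $a_j,\dots,a_r$, it is bounded by a power of $a_j$. This proves
\eqref{eq:est}.

Cusp forms decay rapidly, so the coefficients of $\alpha$ also satisfy
\eqref{eq:est}. In the special frames, $\alpha$ is therefore bounded and $*\alpha$ is
$O(a^{2\mathbf d-2\rho})$. The partial sums of $2\rho-2\mathbf d$ are $dj(m-j-3)$, which is
positive for $1\leq j\leq m/2$ because $m\geq7$. So $*\alpha$ decays exponentially in
$\log a$. In particular, $\alpha$ is square-integrable.

Suppose now that $\alpha$ is exact and coclosed. By \cite[Theorem~7.4]{Bor74}, the
forms that have logarithmic growth in the special frames, together with their
differentials, compute $H^*(Y_K,\C)$. Hence $\alpha=d\beta$ with $\beta$ of logarithmic
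growth. Both $\beta\wedge*\bar\alpha$ and its differential $\alpha\wedge*\bar\alpha$ are
integrable. By Gaffney's form of Stokes' theorem \cite{Gaf54}, we get
$\int\alpha\wedge*\bar\alpha=0$, and so $\alpha=0$. \qed

\end{document}
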